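\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mD}{\mathcal D}
\newcommand{\mL}{\mathcal L}
\newcommand{\mT}{\mathcal T}
\newcommand{\mV}{\mathcal V}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\hW}{\widehat{W}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\sm}{\setminus}
\newcommand{\rk}[1]{\medskip\noindent{\bf #1}\quad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Reshetikhin--Turaev invariants of graph manifolds\\ and the exact range of the modular data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hansen expressed the RT--invariants of all oriented Seifert manifolds through the $S$-- and $T$--matrices of an arbitrary modular category. We extend his formula to all graph manifolds and graph links, and we prove that it has no further extension: the RT--invariants of a link in a closed oriented $3$--manifold are determined by the modular data if and only if the exterior of the link is a graph manifold. The link may be empty. We also show that, for every $r$, there are two unitary modular categories which agree on all colored links in $S^{3}$ with at most $r$ components but differ on a closed hyperbolic $3$--manifold. In particular, no finite set of links gives a complete invariant of modular categories.
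\end{abstract}

\section{Introduction}

The construction of Reshetikhin and Turaev \cite{RT}, \cite{Tu} associates with a modular category an invariant $\tau(M,L)$ of a closed oriented $3$--manifold $M$ containing a colored framed link $L$. In principle the calculation of $\tau(M,L)$ involves the whole structure of the category. In practice one often knows only its modular data, that is, the $S$-- and $T$--matrices and the rank. It is therefore natural to ask for which manifolds and links these data suffice.

Several positive results are known. Turaev \cite[Theorem X.9.3.1]{Tu} gave a formula for plumbings of orientable surfaces, valid for unimodal categories. Hansen \cite[Theorem 4.1]{H} treated arbitrary modular categories and all oriented Seifert manifolds, including those with non-orientable base. Closures of $2$--braids are dealt with in \cite{BD}. More recently Galindo \cite{Ga} obtained a formula for plumbings of tori and anomaly-free categories, and Angelinos \cite{An} studied toral decompositions whose Seifert pieces have orientable base.

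In the other direction, Mignard and Schauenburg \cite{MS} discovered inequivalent modular categories with the same modular data. Examples from their family are separated by the Whitehead link \cite{BD}, the Borromean rings \cite{KMS}, the figure-eight knot and other small links \cite{DT}, mapping class group representations in higher genus \cite{WW}, and certain closed $3$--manifolds \cite{Sh}. Bonderson et al.\ \cite{BD} proposed to find the links whose invariants go beyond the modular data. They also speculated that some finite set of links in $S^{3}$ gives a complete invariant of modular categories. The strongest result on this question known to us is due to Luo and Tian \cite{LT}, who showed that the links with at most two components do not suffice.

In this paper we settle both problems. Firstly, we extend Hansen's formula to all links whose exterior is a graph manifold, cf.\ Theorem~\ref{formula}. The category is arbitrary, the bases may be non-orientable, and the graph may have cycles. This part follows Hansen's method. Secondly, we prove that these are the \emph{only} links whose invariants are determined by the modular data. This is our main result, Theorem~\ref{range}. For a closed manifold $M$ it says that $\tau(M)$ is a function of the modular data precisely when $M$ has simplicial volume zero. For every other $M$, even $|\tau(M)|$ takes arbitrarily many values on unitary categories sharing the same modular data. Thirdly, we show that for no $r$ do the links with at most $r$ components determine a modular category, cf.\ Theorem~\ref{bounded}.

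Our categories are twisted doubles of finite groups, but we never calculate their $S$--matrices. We show instead that the modular data and the colored link invariants can be recovered from invariants of closed manifolds. The problem is then to find a degree three cohomology class of a finite group which vanishes on all manifolds glued along tori from small pieces, but not on all manifolds. We obtain such a class from the pro--$2$ completion of a right-angled reflection group. Sun's virtual domination theorem \cite{Su} carries it to any manifold of positive simplicial volume. The idea of restricting a cocycle to subgroups of small rank also appears, for $(\Z/p)^{3}$, in \cite{LT}.

The paper is arranged as follows. Sections~\ref{sec-graph} and \ref{sec-modular} contain the preliminaries. In Sect.~\ref{sec-RT} we state the three theorems and prove the formula. In Sect.~\ref{sec-recover} we recover colored invariants from closed ones, and in Sect.~\ref{sec-class} we construct the cohomology class and prove Theorem~\ref{bounded}. The proof of Theorem~\ref{range} is completed in Sect.~\ref{sec-positive}.

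\section{Graph manifolds}\label{sec-graph}

All $3$--manifolds are compact and oriented, and they are connected unless we say otherwise. A {\it link} is a pair $(M,L)$, where $M$ is a closed $3$--manifold and $L \subseteq M$ is a framed oriented link, possibly empty. Its {\it exterior} is the complement of an open tubular neighborhood of $L$.

A {\it graph manifold} is a $3$--manifold which can be cut along finitely many disjoint tori into circle bundles over compact surfaces \cite{Wa}. The tori need not be incompressible. This class contains the Seifert manifolds and is closed under connected sums and finite coverings. By geometrization, a $3$--manifold with empty or toral boundary is a graph manifold if and only if none of its prime summands has a hyperbolic piece in its torus decomposition. For a closed manifold this is equivalent to the vanishing of the simplicial volume, see \cite{So}, \cite{AFW}. A {\it graph link} is a link whose exterior is a graph manifold.

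\rk{Plumbing} A {\it plumbing graph} $\Gamma$ is a finite connected graph without loops, multiple edges being allowed, with the following decorations. Each vertex $u$ carries a closed connected surface $\Sigma_{u}$, an integer $e_{u}$ and a finite set of arrows. Each edge carries a sign. We put $\chi_{u}=\chi(\Sigma_{u})$ and let $n_{u}$ be the total number of edges and arrows at $u$. We let $c_{u}$ be the number of cross-caps of $\Sigma_{u}$, so $c_{u}=2-\chi_{u}$ if $\Sigma_{u}$ is non-orientable and $c_{u}=0$ otherwise.

Take over each $\Sigma_{u}$ the disk bundle with oriented total space and Euler number $e_{u}$, and plumb these bundles according to the signed edges. The boundary of the result is denoted $M(\Gamma)$. Each arrow at $u$ gives a circle fiber over $\Sigma_{u}$, framed by the nearby fibers, and these fibers form the link $L(\Gamma)$. All plumbing points and arrows at $u$ are placed in one oriented disk in $\Sigma_{u}$. This gives a meaning to the signs and orients $L(\Gamma)$.

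\begin{lem}\label{plumbed}
Every graph link is homeomorphic, with orientations and framings preserved, to $(M(\Gamma),L(\Gamma))$ for a plumbing graph in which all $\Sigma_{u}$ are spheres.
\end{lem}

\begin{proof}
This is standard, cf.\ \cite{Ne}. By cutting further we may assume that each base is planar or a M\"{o}bius band. The oriented circle bundle over the M\"{o}bius band also fibers over the disk with two exceptional fibers, so it can be cut into bundles with planar bases. Add the tubular neighborhoods of the components of $L$ as further pieces, fibered according to the framings and orientations. Each piece gives a vertex of genus zero. Writing a gluing matrix as a word in the standard generators of $SL(2,\Z)$, we realize it by a nonempty chain of further vertices of genus zero.
\end{proof}

\rk{Surgery presentations} We use the usual diagram of a plumbing, see \cite[Sect.~6.1]{GS}, with the handles and cross-caps drawn as in \cite[Sect.~4]{H}. Choose a maximal tree in $\Gamma$, and take for each vertex an oriented unknot $O_{u}$ with framing $e_{u}-2c_{u}$. Then proceed as follows.
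\begin{enumerate}
\item For each edge $uw$ of the tree, clasp $O_{u}$ and $O_{w}$ with the sign of the edge. The result is a connected sum of Hopf links.
\item For each remaining edge $uw$, add a $0$--framed unknot, push a finger of $O_{u}$ once through it, and let the tip of the finger clasp $O_{w}$ with the sign of the edge.
\item For each handle of an orientable $\Sigma_{u}$, add two $0$--framed components forming Borromean rings with $O_{u}$, as in \cite[Fig.~1]{H}.
\item For each cross-cap of $\Sigma_{u}$, insert in $O_{u}$ the tangle of \cite[Fig.~4]{H}. Its closed component has framing $0$ and linking number $-2$ with $O_{u}$.
\end{enumerate}
Surgery along this link gives $M(\Gamma)$. An arrow at $u$ is represented by a $0$--framed positive meridian of $O_{u}$.

\section{Modular categories and twisted doubles}\label{sec-modular}

We follow the conventions of \cite{Tu} and \cite[Sect.~3]{H}. A modular category $(\mV,\{V_{i}\}_{i \in I})$ always comes with a chosen rank $\mD$. The unit object has index $0$, the dimension of $V_{i}$ is $d_{i}$, and the diagonal entries of $T$ are the twists $v_{i}$. We put
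$$
s=\mD^{-1}S, \qquad \kappa=\mD^{-1}\sum_{i \in I} v_{i}^{-1}d_{i}^{2}.
$$
Then $s$ is symmetric, $s_{0,i}=d_{i}/\mD$ is invertible, and $(s^{-1})_{i,j}=s_{i^{*},j}$. Let $\nu_{i}$ be the Frobenius--Schur indicator of $V_{i}$. It equals the element $\varepsilon_{i}$ of \cite[Sect.~3]{H} if $i=i^{*}$, and it is zero otherwise.

For a map $\lambda$ from the set of components of $L$ to $I$, we write $L_{\lambda}$ for the resulting colored link. If $M$ is obtained by surgery on an $m$--component framed link $O \subseteq S^{3}$ whose linking matrix has signature $\sigma$, then
\begin{equation}\label{eq:def}
\tau_{\mV}(M,L_{\lambda})=\kappa^{\sigma}\mD^{-m-1}\sum_{x \in I^{m}} d_{x_{1}}\cdots d_{x_{m}}\, F(O_{x} \cup L_{\lambda}),
\end{equation}
where $F$ is the invariant of colored links in $S^{3}$. We omit the index $\mV$ when possible.

An {\it isomorphism of modular data} between two modular categories $\mV$, $\mV'$ with the same ground ring and with $\mD=\mD'$ is a bijection $\phi\colon I \to I'$ such that $\phi(0)=0$, $S'_{\phi(i),\phi(j)}=S_{i,j}$ and $v'_{\phi(i)}=v_{i}$. The invariants of $(M,L)$ are {\it determined by the modular data} if
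$$
\tau_{\mV'}(M,L_{\phi \circ \lambda})=\tau_{\mV}(M,L_{\lambda})
$$
for all such $\mV,\mV',\phi$ and all $\lambda$.

\rk{Gluing along tori} We need the following facts about the associated TQFT, see \cite[Chap.~IV]{Tu} and \cite[Sect.~5]{H}. The module of a parametrized torus has a basis $\{b_{i}\}_{i \in I}$, where $b_{i}$ is the vector of the standard solid torus with core colored by $V_{i}$. The exterior of a link $(M,L)$, with boundary parametrized by the framing, defines the linear form
\begin{equation}\label{eq:form}
b_{\lambda_{1}} \otimes \cdots \otimes b_{\lambda_{n}} \mapsto \tau(M,L_{\lambda}).
\end{equation}
Disjoint union corresponds to tensor product. Gluing corresponds to composition up to a factor $\kappa^{a}$, where the integer $a$ is a Maslov index. It depends neither on the colors nor on the category.

Suppose that $\mV$ is unitary, $\mD>0$ and $\kappa=1$. Then the $b_{i}$ are orthonormal, and reversing the orientation of a cobordism gives the adjoint operator \cite[Sects.~IV.10, IV.11]{Tu}. So if $L \neq \emptyset$ has exterior $X$, the double $DX$ satisfies
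\begin{equation}\label{eq:double}
\tau(DX)=\sum_{\lambda} |\tau(M,L_{\lambda})|^{2}.
\end{equation}

\rk{Twisted doubles} Let $G$ be a finite group and $\omega \in H^{3}(G;\F_{2})$. We let $\mV(G,\omega)$ be the Drinfeld center of the category of $G$--graded complex vector spaces with associator $(-1)^{\omega}$. This is a unitary modular category, so its dimensions $d_{i}$ are positive. We take $\mD=|G|$, and then $\kappa=1$. For a closed $3$--manifold $M$ and $\rho\colon \pi_{1}(M) \to G$ we put
$$
\omega(M,\rho)=\langle \rho^{*}\omega,[M] \rangle \in \F_{2}.
$$
The RT--invariant of a center is the state sum invariant of the underlying spherical category \cite[Theorem 17.1]{TV}. In our case this is the Dijkgraaf--Witten invariant \cite{DW}. Writing $\tau_{G,\omega}$ for $\tau_{\mV(G,\omega)}$ we thus have
\begin{equation}\label{eq:DW}
\tau_{G,\omega}(M)=\frac{1}{|G|}\sum_{\rho \in \Hom(\pi_{1}(M),G)} (-1)^{\omega(M,\rho)}.
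\end{equation}
The trivial homomorphism contributes $+1$ to this sum. Hence
\begin{equation}\label{eq:strict}
|\tau_{G,\omega}(M)|<\tau_{G,0}(M) \quad \text{if } \omega(M,\rho) \neq 0 \text{ for some } \rho.
\end{equation}

\section{The Reshetikhin--Turaev invariants of graph links}\label{sec-RT}

For a plumbing graph $\Gamma$, let $\Gamma_{0}$ and $\Gamma_{1}$ be its sets of vertices and edges. Let $A_{\Gamma}$ be the symmetric matrix indexed by those vertices $u$ for which $\Sigma_{u}$ is \emph{orientable}, with diagonal entries $e_{u}$ and with $(u,w)$--entry equal to the sum of the signs of the edges joining $u$ and $w$. Let $\sigma(\Gamma)$ be its signature.

\begin{thm}\label{formula}
For any modular category, any plumbing graph $\Gamma$ and any coloring $\lambda$ of its arrows,
\begin{align*}
\tau(M(\Gamma),L(\Gamma)_{\lambda})=\kappa^{\sigma(\Gamma)} \sum_{x\colon \Gamma_{0} \to I}\ &\prod_{u \in \Gamma_{0}} \Big( \nu_{x_{u}}^{c_{u}}\, v_{x_{u}}^{e_{u}}\, s_{0,x_{u}}^{\chi_{u}-n_{u}} \prod_{a} s_{x_{u},\lambda(a)} \Big) \\
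\times &\prod_{uw \in \Gamma_{1}} (s^{\pm 1})_{x_{u},x_{w}}.
\end{align*}
Here $a$ runs over the arrows at $u$, the exponent $\pm 1$ is the sign of the edge, and $\nu_{i}^{0}=1$ for all $i$.
\end{thm}

For a star-shaped graph without arrows, whose legs are chains of spheres, this is the formula of \cite[Theorem 4.1]{H}. The indicators $\nu_{i}$ can be expressed through $S$ and $T$ by Bantay's formula \cite{Ba}. We do not need this, since Lemma~\ref{plumbed} allows us to avoid them.

\begin{thm}\label{range}
Let $L$ be a framed oriented link, possibly empty, in a closed oriented $3$--manifold $M$. The invariants of $(M,L)$ are determined by the modular data if and only if the exterior of $L$ is a graph manifold.

If the exterior is not a graph manifold, then for every $k \geq 1$ there are unitary modular categories $\mV_{0},\ldots,\mV_{k}$ with isomorphic modular data such that the numbers
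$$
\sum_{\lambda} |\tau_{\mV_{j}}(M,L_{\lambda})|^{2}, \qquad j=0,\ldots,k,
$$
are pairwise distinct.
\end{thm}

In particular every hyperbolic knot, link or closed $3$--manifold goes beyond the modular data. Note that the sums in the theorem do not involve any identification of the colors of the different categories.

\begin{thm}\label{bounded}
For every $r$ there are a finite $2$--group $G$, a class $\omega \in H^{3}(G;\F_{2})$ and an isomorphism $\phi$ from the modular data of $\mV(G,0)$ to those of $\mV(G,\omega)$ with the following properties.
\begin{enumerate}
\item[{\rm (i)}] If the exterior $X$ of a link $(M,L)$ satisfies $\dim H_{1}(X;\F_{2}) \leq r$, then $\tau_{G,\omega}(M,L_{\phi \circ \lambda})=\tau_{G,0}(M,L_{\lambda})$ for all $\lambda$. This applies to every link in $S^{3}$ with at most $r$ components.
\item[{\rm (ii)}] There is a closed hyperbolic $3$--manifold $N$ with $|\tau_{G,\omega}(N)|<\tau_{G,0}(N)$. Hence the two modular categories are inequivalent.
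\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{formula}]
We apply (\ref{eq:def}) to the surgery presentation of Sect.~\ref{sec-graph}. Let $\beta=|\Gamma_{1}|-|\Gamma_{0}|+1$ be the number of edges outside the maximal tree. The surgery link has $m=|\Gamma_{0}|+\beta+\sum_{u}(2-\chi_{u})$ components. Fix the colors $x_{u}$ of the $O_{u}$, and sum over the colors of all other surgery components with the weights in (\ref{eq:def}). Write $S^{\pm}=\mD s^{\pm 1}$.

Consider a vertex $u$ and put $i=x_{u}$. A handle of $\Sigma_{u}$ can be removed at the cost of a factor $\mD^{4}d_{i}^{-2}$, by the proof of \cite[Theorem 4.1]{H}. A cross-cap gives the factor $\nu_{i}v_{i}^{2}\mD^{2}d_{i}^{-1}$, by \cite[Lemma 4.2]{H}. An arrow $a$ gives $S_{i,\lambda(a)}d_{i}^{-1}$, and the framing gives $v_{i}^{e_{u}-2c_{u}}$.

Next consider an edge $uw$ outside the tree, and put $i=x_{u}$, $j=x_{w}$. Its $0$--framed unknot encircles two oppositely directed strands of color $i$. Summing over the color of this unknot replaces the two strands by a cup and a cap and gives the factor $\mD^{2}d_{i}^{-1}$, see \cite[Fig.~6]{H}. The finger is now cut in two. Its base retracts into $O_{u}$, and its tip shrinks to a $0$--framed meridian of $O_{w}$ with color $i$. The edge therefore contributes $\mD^{2}S^{\pm}_{i,j}(d_{i}d_{j})^{-1}$.

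What remains is a connected sum of Hopf links. Its invariant is the product of a factor $d_{x_{u}}$ for each vertex and a factor $S^{\pm}_{x_{u},x_{w}}(d_{x_{u}}d_{x_{w}})^{-1}$ for each edge of the tree. Including the weights $d_{x_{u}}$ from (\ref{eq:def}) we get
$$
\tau=\kappa^{\sigma}\mD^{t}\sum_{x} \prod_{u} \Big( \nu_{x_{u}}^{c_{u}} v_{x_{u}}^{e_{u}} d_{x_{u}}^{\chi_{u}-n_{u}} \prod_{a} S_{x_{u},\lambda(a)} \Big) \prod_{uw} S^{\pm}_{x_{u},x_{w}},
$$
where $t=-m-1+2\beta+2\sum_{u}(2-\chi_{u})=|\Gamma_{1}|-\sum_{u}\chi_{u}$. Since $\sum_{u} n_{u}$ is $2|\Gamma_{1}|$ plus the number of arrows, the factor $\mD^{t}$ is absorbed exactly when we pass from $S$ to $s$.

Finally we find the signature $\sigma$. The components added in steps 2 and 3 give zero rows in the linking matrix. The row of a cross-cap component at $u$ has one nonzero entry, in the column of $O_{u}$. By simultaneous row and column operations with one such row, we split off a block of signature zero containing $O_{u}$ and its cross-cap components, and no other entry changes. After doing this for each non-orientable $\Sigma_{u}$ we are left with $A_{\Gamma}$. Hence $\sigma=\sigma(\Gamma)$.
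\end{proof}

If all $\Sigma_{u}$ are spheres, the formula involves only $S$, $T$ and $\mD$. Together with Lemma~\ref{plumbed} this proves the `if' part of Theorem~\ref{range}.

\section{Recovering colored invariants from closed manifolds}\label{sec-recover}

From now on all categories are modular fusion categories over $\C$. Let $\mL$ be any family of links. An {\it $\mL$--manifold} is a closed $3$--manifold which can be cut along tori into circle bundles and copies of exteriors of members of $\mL$.

\begin{prop}\label{recover}
Suppose that $\tau_{\mV}(Y)=\tau_{\mV'}(Y)$ for every $\mL$--manifold $Y$. Then $\mD=\mD'$, and there are a bijection $\phi\colon I \to I'$ with $\phi(0)=0$ and signs $\eta_{i}=d'_{\phi(i)}/d_{i} \in \{\pm 1\}$ such that
\begin{equation}\label{eq:signs}
v'_{\phi(i)}=v_{i}, \qquad S'_{\phi(i),\phi(j)}=\eta_{i}\eta_{j}S_{i,j},
\end{equation}
and such that
$$
\tau_{\mV'}(M,L_{\phi \circ \lambda})=\eta_{\lambda_{1}}\cdots\eta_{\lambda_{n}}\,\tau_{\mV}(M,L_{\lambda})
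$$
for all $(M,L) \in \mL$ and all colorings $\lambda=(\lambda_{1},\ldots,\lambda_{n})$. If both categories have positive dimensions, then all $\eta_{i}$ equal $1$.
\end{prop}

The last step of the proof is of the kind used by Lov\'{a}sz \cite{Lov} to recover a weighted graph from its homomorphism numbers, see also \cite{Y}. The genus one pieces $P_{k}$ below are the vertex blocks of \cite{Ga}.

\begin{proof}
Let $e>0$ be a common multiple of the orders of $T$ and $T'$, which are finite by Vafa's theorem \cite[Theorem 3.1.19]{BK}. By Theorem~\ref{formula}, the circle bundles over the torus with Euler numbers $0$ and $e$ have invariants $|I|$ and $\kappa |I|$. Hence $|I|=|I'|$ and $\kappa=\kappa'$.

For a link $(M,L)$ with $n$ ordered components define $f_{L}\colon I^{n} \to \C$ by
$$
f_{L}(x)=\frac{\tau_{\mV}(M,L_{x})}{s_{0,x_{1}} \cdots s_{0,x_{n}}},
$$
and define $f'_{L}$ in the same way from $\mV'$. We add the following four links to $\mL$. Their exteriors are circle bundles, so the class of $\mL$--manifolds does not change.
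\begin{center}
\begin{tabular}{ll}
the unknot in $S^{3}$ with framing $1$: & $f_{L}(i)=v_{i}$,\\
the positive Hopf link in $S^{3}$: & $f_{L}(i,j)=s_{i,j}/(s_{0,i}s_{0,j})$,\\
one fiber in $S^{2} \times S^{1}$: & $f_{L}(i)=\mD\,\delta_{i,0}$,\\
two opposite fibers in $S^{2} \times S^{1}$: & $f_{L}(i,j)=\delta_{i,j}\,s_{0,i}^{-2}$.
\end{tabular}
\end{center}

Let $L_{1},\ldots,L_{q}$ be members of $\mL$, repetitions being allowed, and let $j_{a}$ be a map from the set of components of $L_{a}$ to $\{1,\ldots,m\}$. We claim that
\begin{equation}\label{eq:moments}
\sum_{x \in I^{m}} \prod_{a=1}^{q} f_{L_{a}}(x \circ j_{a})=\sum_{x' \in (I')^{m}} \prod_{a=1}^{q} f'_{L_{a}}(x' \circ j_{a}).
\end{equation}
Let $P_{k}$ be the exterior of $k \geq 0$ parallel fibers in $T^{2} \times S^{1}$, regarded as a cobordism from the empty surface to $k$ tori. Parametrize each torus so that the standard meridian goes to a fiber and the standard longitude to a boundary circle of the base. If a removed neighborhood with core colored by $j$ is glued through this parametrization to the standard solid torus with core colored by $i$, the result is a $0$--framed Hopf link in $S^{3}$. We choose the sign of the parametrization so that this link is positive. Up to a power of $\kappa$, the removed neighborhood is then the linear form $b_{i} \mapsto s_{i,j}$. On the other hand, by Theorem~\ref{formula}, the manifold $T^{2} \times S^{1}$ with fibers colored $\lambda_{1},\ldots,\lambda_{k}$ has invariant $\sum_{i} s_{0,i}^{-k}s_{i,\lambda_{1}}\cdots s_{i,\lambda_{k}}$. Since $s$ is invertible, it follows that
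\begin{equation}\label{eq:P}
\tau(P_{k})=\kappa^{a_{k}}\sum_{i \in I} s_{0,i}^{-k}\, b_{i}^{\otimes k},
\end{equation}
with an integer $a_{k}$ independent of the category.

For each $l \in \{1,\ldots,m\}$ take a copy of $P_{k}$, where $k$ is the total number of components sent to $l$ by $j_{1},\ldots,j_{q}$. Glue its boundary tori to the corresponding boundary tori of the exteriors of the $L_{a}$. We get a closed, possibly disconnected manifold whose components are $\mL$--manifolds. By (\ref{eq:form}) and (\ref{eq:P}), its invariant is the left-hand side of (\ref{eq:moments}) times a power of $\kappa$ whose exponent does not depend on the category. This proves the claim.

Now let $\mL_{0}$ be a finite subfamily of $\mL$ containing the four links above, and put $m=|I|$. For $x \in I^{m}$ let $\Phi(x)$ be the vector of all numbers $f_{L}(x \circ j)$, indexed by the finitely many pairs $(L,j)$ with $L \in \mL_{0}$. Define $\Phi'$ similarly. By (\ref{eq:moments}) we have $\sum_{x} p(\Phi(x))=\sum_{x'} p(\Phi'(x'))$ for every monomial $p$, and hence for every polynomial $p$. By interpolation, $\Phi$ and $\Phi'$ have the same image. Choose $x$ to be a bijection $\{1,\ldots,m\} \to I$, choose $x'$ with $\Phi'(x')=\Phi(x)$, and put $\phi=x' \circ x^{-1}$. Then
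\begin{equation}\label{eq:match}
f'_{L}(\phi \circ \lambda)=f_{L}(\lambda)
\end{equation}
for all $L \in \mL_{0}$ and all $\lambda$. There are only finitely many maps $I \to I'$, so one of them satisfies (\ref{eq:match}) for all $L \in \mL$.

The fourth link shows that $\phi$ is injective, hence bijective, and that $s'_{0,\phi(i)}=\pm s_{0,i}$. The third link gives $\phi(0)=0$ and $\mD=\mD'$. The remaining assertions are restatements of (\ref{eq:match}).
\end{proof}

\begin{cor}
Two modular categories over $\C$ give the same invariants of all closed graph manifolds if and only if $\mD=\mD'$ and {\rm (\ref{eq:signs})} holds for some bijection $\phi$ with $\phi(0)=0$ and some signs $\eta_{i}$.
\end{cor}

\begin{proof}
One direction is Proposition~\ref{recover} with $\mL=\emptyset$. For the other, use Lemma~\ref{plumbed} and Theorem~\ref{formula}. We may assume $\eta_{0}=1$, and then each $\eta_{x_{u}}$ occurs with total exponent $\chi_{u}=2$.
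\end{proof}

\section{A cohomology class of a finite $2$--group}\label{sec-class}

Call a closed $3$--manifold {\it $r$--small} if it can be cut along tori into pieces $X$ with $\dim H_{1}(X;\F_{2}) \leq r$. A compact surface can be cut along two-sided circles into disks, annuli, pairs of pants and M\"{o}bius bands. So a circle bundle can be cut into pieces with $\dim H_{1}(X;\F_{2}) \leq 3$, and closed graph manifolds are $3$--small.

\begin{prop}\label{class}
For every $r$ there are a finite $2$--group $G$ and a class $\omega \in H^{3}(G;\F_{2})$ such that
\begin{enumerate}
\item[{\rm (i)}] $\omega(Y,\rho)=0$ for every $r$--small $Y$ and every $\rho\colon \pi_{1}(Y) \to G$;
\item[{\rm (ii)}] $\omega(N,\rho_{0}) \neq 0$ for some closed hyperbolic $3$--manifold $N$ and some $\rho_{0}\colon \pi_{1}(N) \to G$.
\end{enumerate}
\end{prop}

\rk{Preliminaries} Consider a finite simple graph with vertex set $J$. Its right-angled Coxeter group $W$ is generated by involutions indexed by $J$, subject to the relations that adjacent generators commute. For $R \subseteq J$, the subgroup $W_{R}$ generated by $R$ is the Coxeter group of the induced subgraph. Killing the other generators gives a retraction $p_{R}\colon W \to W_{R}$, and $p_{R}p_{R'}=p_{R \cap R'}$.

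In this section a hat denotes the pro--$2$ completion, and $\Z_{2}$ is the group of $2$--adic integers. The retractions extend to $\hW$, so each $\hW_{R}$ is a closed subgroup of $\hW$. Let $\lk(y)$ be the set of neighbors of $y \in J$. If $\lk(y) \neq J \sm \{y\}$, we have a nontrivial splitting
\begin{equation}\label{eq:amalgam}
W=W_{J \sm \{y\}} *_{W_{\lk(y)}} W_{\lk(y) \cup \{y\}}.
\end{equation}
The group $\hW$ is the pro--$2$ amalgam of the completions of these three groups. This amalgam is proper, i.e.\ the three completions embed in it.

We use the following facts from \cite[Sects.~3 and 4]{RZ}. A proper pro--$2$ amalgam acts on a pro--$2$ tree, here denoted $\mT_{y}$. The vertex stabilizers are the conjugates of the two factors, and the edge stabilizers are the conjugates of the amalgamated subgroup. The action yields a Mayer--Vietoris sequence in continuous cohomology. Moreover:
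\begin{enumerate}
\item[(T1)] a finite $2$--group acting on a pro--$2$ tree fixes a vertex;
\item[(T2)] a pro--$2$ group acting freely on a pro--$2$ tree is a free pro--$2$ group;
\item[(T3)] in an action of a pro--$2$ group on a pro--$2$ tree, an element which fixes two distinct vertices fixes an edge.
\end{enumerate}

The next lemma is a pro--$2$ counterpart of results of Wilton and Zalesskii \cite{WZ} on profinite completions of hyperbolic virtually special groups. For the corresponding arguments with right-angled Artin groups see \cite{CPZ} and \cite{Lor}.

\begin{lem}\label{Coxeter}
Suppose that the graph has no induced cycle of length four.
\begin{enumerate}
\item[{\rm (a)}] Every element of finite order in $\hW$ is conjugate into $W_{R}$ for a set $R$ of pairwise adjacent vertices.
\item[{\rm (b)}] $\hW$ has no closed subgroup isomorphic to $\Z_{2} \times \Z_{2}$.
\item[{\rm (c)}] If $H \subseteq \hW$ is an open subgroup with preimage $H_{0} \subseteq W$, then $H^{*}(H;\F_{2}) \to H^{*}(H_{0};\F_{2})$ is an isomorphism.
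\end{enumerate}
\end{lem}

\begin{proof}
By Shapiro's lemma, (c) follows if $H^{*}(\hW;B) \to H^{*}(W;B)$ is an isomorphism for every finite continuous $\F_{2}[\hW]$--module $B$. We prove this statement, (a) and (b) by induction on $|J|$. For a complete graph $W=\hW$ is finite and there is nothing to prove. Otherwise there is a splitting (\ref{eq:amalgam}). Then (a) follows from (T1), and the statement on cohomology follows by applying the five lemma to the two Mayer--Vietoris sequences.

For (b), suppose that $A \cong \Z_{2} \times \Z_{2}$ is a closed subgroup. By (T2), some $b \neq 1$ in $A$ fixes a vertex of the tree. Let $R \subseteq J$ be a set of minimal size such that $b$ is conjugate into $\hW_{R}$. Then $R \neq J$, and after conjugating $A$ we may assume $b \in \hW_{R}$. Let $R^{\perp}$ be the set of vertices outside $R$ which are adjacent to all vertices in $R$.

Let $y \notin R \cup R^{\perp}$, so that $R \cap \lk(y) \neq R$. If $b$ were conjugate into $\hW_{\lk(y)}$, then by applying $p_{R}$ we would find that $b$ is conjugate into $\hW_{R \cap \lk(y)}$, against the choice of $R$. So $b$ fixes no edge of $\mT_{y}$. It fixes the base vertex with stabilizer $\hW_{J \sm \{y\}}$, and by (T3) it fixes no other vertex. Since $A$ commutes with $b$, it fixes this vertex too. Thus $p_{J \sm \{y\}}$ is the identity on $A$. Composing these retractions over all such $y$, we get
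$$
A \subseteq \hW_{R \cup R^{\perp}}=\hW_{R} \times \hW_{R^{\perp}}.
$$
As $b$ has infinite order, $R$ contains two non-adjacent vertices. There is no induced cycle of length four, so the vertices of $R^{\perp}$ are pairwise adjacent and $\hW_{R^{\perp}}$ is finite. Hence $A \cap \hW_{R}$ is open in $A$ and is isomorphic to $\Z_{2} \times \Z_{2}$. This contradicts the induction hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{class}]
{\bf 1)} {\it The manifold $N$.} There are compact right-angled polyhedra in $\mathbb{H}^{3}$ with arbitrarily many pairwise disjoint faces, for instance the L\"{o}bell polyhedra, bounded by two $n$--gons and $2n$ pentagons, $n \geq 5$. Let $W$ be the reflection group of such a polyhedron. It is the right-angled Coxeter group of the adjacency graph of the faces. This graph has no induced cycle of length four, since $W$ does not contain $\Z^{2}$.

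The kernel $\pi$ of $W \to (\Z/2)^{J}$ is torsion-free and preserves orientation, so $N=\mathbb{H}^{3}/\pi$ is a closed oriented hyperbolic $3$--manifold. If $R$ consists of $k$ pairwise disjoint faces, then $p_{R}$ maps $\pi$ onto the commutator subgroup of a free product of $k$ copies of $\Z/2$. This subgroup is free of rank $1+(k-2)2^{k-1}$. We can therefore arrange that $\dim H^{1}(N;\F_{2})>r$.

Let $\Pi$ be the kernel of $\hW \to (\Z/2)^{J}$. The image of $\pi$ is dense in $\Pi$. By Lemma~\ref{Coxeter}(a) the group $\Pi$ is torsion-free. By (b), any two commuting elements of $\Pi$ therefore lie in a procyclic subgroup. By (c) we have $H^{*}(\Pi;\F_{2})=H^{*}(N;\F_{2})$.

{\bf 2)} {\it A first quotient.} Let $\omega_{\Pi}$ be the nonzero element of $H^{3}(\Pi;\F_{2})$. The top class of $N$ vanishes mod $2$ on every connected double covering. So by (c), $\omega_{\Pi}$ vanishes on each of the finitely many open subgroups $H \subseteq \Pi$ of index two. Continuous cohomology is the direct limit of the cohomology of the finite quotients. Hence there is an open normal subgroup $U$ of $\Pi$, contained in all these $H$, such that $\omega_{\Pi}$ is inflated from a class $\omega_{Q}$ on $Q=\Pi/U$ which vanishes on every $H/U$. The groups $H/U$ are the maximal subgroups of the $2$--group $Q$. Thus $\omega_{Q}$ vanishes on every proper subgroup of $Q$. Moreover $\dim H^{1}(Q;\F_{2})=\dim H^{1}(\Pi;\F_{2})>r$.

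{\bf 3)} {\it A second quotient.} For an open normal subgroup $U' \subseteq U$ of $\Pi$, consider the set of pairs in $\Pi \times \Pi$ which commute modulo $U'$ and whose images generate a non-cyclic subgroup of $Q$. These sets are closed and decrease with $U'$. Their intersection is empty by 1). By compactness one of them is empty. For such a $U'$, let $G=\Pi/U'$ and let $\omega$ be the inflation of $\omega_{Q}$ to $G$. Then any two commuting elements of $G$ generate a subgroup with cyclic image in $Q$. The natural map $\rho_{0}\colon \pi \to G$ satisfies (ii).

{\bf 4)} {\it Vanishing.} Let $Y$ be cut along tori into pieces $X_{1},\ldots,X_{n}$ with $\dim H_{1}(X_{l};\F_{2}) \leq r$, and let $\rho\colon \pi_{1}(Y) \to G$. Let $g\colon Y \to BQ$ induce the composition of $\rho$ with $G \to Q$. The fundamental group of a cutting torus has cyclic image in $Q$, by 3). A homomorphism from $\Z^{2}$ to a cyclic group kills a primitive element. Hence the restriction of $g$ to each cutting torus extends over a solid torus bounded by it.

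Use the same solid torus and the same extension on both sides of each cutting torus to fill in the pieces. We obtain closed manifolds $\overline{X}_{l}$ and maps $g_{l}\colon \overline{X}_{l} \to BQ$. Every solid torus occurs twice, with opposite orientations, so
$$
g_{*}[Y]=\sum_{l} (g_{l})_{*}[\overline{X}_{l}].
$$
We have $\dim H^{1}(\overline{X}_{l};\F_{2}) \leq r<\dim H^{1}(Q;\F_{2})$. The image of $\pi_{1}(\overline{X}_{l})$ is therefore a proper subgroup of $Q$, and $\omega_{Q}$ vanishes on it by 2). This proves (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bounded}]
We may assume $r \geq 3$. Take $G$, $\omega$ and $N$ from Proposition~\ref{class}, and let $\mL$ be the family of all links whose exterior $X$ has $\dim H_{1}(X;\F_{2}) \leq r$. Every $\mL$--manifold is $r$--small. By (\ref{eq:DW}), $\tau_{G,0}$ and $\tau_{G,\omega}$ agree on all $\mL$--manifolds. Both categories have positive dimensions, so Proposition~\ref{recover} gives an isomorphism of modular data satisfying (i). Part (ii) follows from (\ref{eq:strict}).
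\end{proof}

\begin{cor}
For every $g$ there are inequivalent unitary modular categories which give isomorphic representations of the mapping class group of each closed oriented surface of genus at most $g$.
\end{cor}

\begin{proof}
Take $r=2g+1$ in Theorem~\ref{bounded}. Since $\kappa=1$ the representations are linear, and they are unitary. Their characters are the invariants of the mapping tori, and these agree by (i).
\end{proof}

\begin{rem}
The field $\F_{2}$ in Theorem~\ref{bounded}(i) cannot be replaced by $\mathbb{Q}$. Indeed, add a large common multiple of the orders of the two $T$--matrices to all framings in a surgery presentation of $N$. This gives a rational homology sphere, and by (\ref{eq:def}) neither invariant changes. We also note that $G$ was found by a compactness argument, which gives no bound on its order.
\end{rem}

\section{The case of positive simplicial volume}\label{sec-positive}

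In this section we prove the remaining part of Theorem~\ref{range}. Let $G$ be any finite group. We call $\omega \in H^{3}(G;\F_{2})$ {\it graph-null} if $\omega(Y,\rho)=0$ for all closed graph manifolds $Y$ and all $\rho$. Sums and pullbacks of graph-null classes are graph-null. By (\ref{eq:DW}) and Proposition~\ref{recover} with $\mL=\emptyset$, the categories $\mV(G,\omega)$ and $\mV(G,0)$ have isomorphic modular data whenever $\omega$ is graph-null.

\begin{thm}\label{Sun}
{\rm \cite[Theorem 1.2]{Su}} Let $M$ and $N$ be closed oriented $3$--manifolds, and suppose that $M$ has positive simplicial volume. Then some finite covering of $M$ admits a map of degree one to $N$.
\end{thm}

\begin{lem}\label{transfer}
Let $M$ be a closed $3$--manifold which is not a graph manifold. Then there are a finite group $E$, a graph-null class $\theta \in H^{3}(E;\F_{2})$ and a homomorphism $\rho\colon \pi_{1}(M) \to E$ with $\theta(M,\rho) \neq 0$.
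\end{lem}

\begin{proof}
Take $G,\omega,N,\rho_{0}$ from Proposition~\ref{class} with $r=3$, so that $\omega$ is graph-null. By Theorem~\ref{Sun} there is a connected covering $M' \to M$ of some finite degree $d$ with a degree one map $M' \to N$. Composing with $\rho_{0}$ we get $\psi\colon \pi_{1}(M') \to G$ with $\omega(M',\psi) \neq 0$.

Let $E=G^{d} \rtimes \mathfrak{S}_{d}$ be the wreath product with the symmetric group. Let $E_{1} \subseteq E$ be the stabilizer of $1 \in \{1,\ldots,d\}$, and let $q\colon E_{1} \to G$ be the homomorphism given by the first coordinate. Define $\theta$ to be the transfer of $q^{*}\omega$ from $E_{1}$ to $E$.

Let $Y$ be a closed $3$--manifold and $\rho\colon \pi_{1}(Y) \to E$. The covering $BE_{1} \to BE$ pulls back to a covering of $Y$, whose components $Y_{l}$ come with homomorphisms $\rho_{l}\colon \pi_{1}(Y_{l}) \to E_{1}$. By naturality of the transfer,
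\begin{equation}\label{eq:transfer}
\theta(Y,\rho)=\sum_{l} \omega(Y_{l},q \circ \rho_{l}).
\end{equation}
Finite coverings of graph manifolds are graph manifolds, so $\theta$ is graph-null.

Now choose left coset representatives $t_{1}=1,t_{2},\ldots,t_{d}$ of $\pi_{1}(M')$ in $\pi_{1}(M)$. For $\gamma \in \pi_{1}(M)$ write $\gamma t_{i}=t_{\gamma(i)}h_{i}(\gamma)$ with $h_{i}(\gamma) \in \pi_{1}(M')$. The permutation $i \mapsto \gamma(i)$ and the elements $\psi(h_{i}(\gamma))$ define the induced homomorphism $\rho\colon \pi_{1}(M) \to E$. The associated covering is $M'$, and $q \circ \rho=\psi$ on $\pi_{1}(M')$. By (\ref{eq:transfer}) we get $\theta(M,\rho)=\omega(M',\psi) \neq 0$.
\end{proof}

By (\ref{eq:strict}) this already shows that $\tau(M)$ is not determined by the modular data. To get arbitrarily many values we must make sure that the twisted invariant is not zero.

\begin{lem}\label{nonzero}
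In Lemma~\ref{transfer} we can arrange in addition that $\tau_{E,\theta}(M) \neq 0$.
\end{lem}

\begin{proof}
Start with $E$ and $\theta$ as in Lemma~\ref{transfer}. For a finite group $C$ let $E_{C}=C^{E} \rtimes E$ be the regular wreath product, and let $\theta_{C}$ be the inflation of $\theta$. The projection $E_{C} \to E$ splits, so $(E_{C},\theta_{C})$ also satisfies the conclusion of Lemma~\ref{transfer}. Put $\pi=\pi_{1}(M)$. By (\ref{eq:DW}),
\begin{equation}\label{eq:lifts}
|E_{C}|\,\tau_{E_{C},\theta_{C}}(M)=\sum_{\rho \in \Hom(\pi,E)} (-1)^{\theta(M,\rho)}\,w_{\rho}(C),
\end{equation}
where $w_{\rho}(C)$ is the number of lifts of $\rho$ to $E_{C}$.

A lift of $\rho$ is the same as a functor to $C$ from the groupoid of the action of $\pi$ on $E$. If $h=|\rho(\pi)|$, this groupoid has $|E|/h$ components, each with $h$ objects and with isotropy group $\ker\rho$. Therefore
$$
w_{\rho}(C)=\left( |C|^{h-1}\,|\Hom(\ker\rho,C)| \right)^{|E|/h}.
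$$
Each $w_{\rho}$ is thus a character of the monoid of isomorphism classes of finite groups under direct product. Distinct characters of a monoid are linearly independent. Let $w_{1}$ be the character belonging to the trivial homomorphism. It suffices to show that $w_{\rho}=w_{1}$ implies $\theta(M,\rho)=0$. For then $w_{1}$ has a positive total coefficient in (\ref{eq:lifts}), and the sum is nonzero for some $C$.

Suppose that $w_{\rho}=w_{1}$, and let $M_{\rho}$ be the covering of $M$ with group $\ker\rho$. Then the fundamental groups of the two closed manifolds
$$
M_{\rho}\,\#\,\big(\#^{h-1}(S^{1} \times S^{2})\big) \qquad \text{and} \qquad \#^{h}M
$$
have the same number of homomorphisms to every finite group. By induction on the order of the target they have the same number of epimorphisms, so their profinite completions are isomorphic \cite{DFPR}. Fundamental groups of closed $3$--manifolds are good in the sense of Serre, that is, they have the same cohomology with finite coefficients as their profinite completions \cite[Chap.~5]{AFW}. So the two groups have isomorphic $H^{3}(\,\cdot\,;\F_{p})$ for every prime $p$. For large $p$ the dimension of this space is the number of aspherical prime summands of the manifold.

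Let $M_{1},\ldots,M_{a}$ be the aspherical prime summands of $M$. Counting the aspherical summands of the two manifolds above, we get
$$
\sum_{l=1}^{a} \frac{h}{|\rho(\pi_{1}(M_{l}))|}=ha.
$$
Hence $\rho$ is trivial on each $\pi_{1}(M_{l})$. The other prime summands of $M$ are spherical or equal to $S^{1} \times S^{2}$, so they are graph manifolds. Since $\theta(M,\rho)$ is the sum of the contributions of the prime summands and $\theta$ is graph-null, we conclude that $\theta(M,\rho)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{range}]
Graph links were treated in Sect.~\ref{sec-RT}. It remains to prove the second assertion, which implies the `only if' part of the first.

Assume first that $L=\emptyset$, so $M$ is not a graph manifold. Take $E$ and $\theta$ from Lemma~\ref{nonzero}. By (\ref{eq:strict}),
$$
0<|\tau_{E,\theta}(M)|<\tau_{E,0}(M).
$$
For $0 \leq j \leq k$ let $\theta_{j} \in H^{3}(E^{k};\F_{2})$ be the sum of the pullbacks of $\theta$ under the first $j$ projections, and let $\mV_{j}=\mV(E^{k},\theta_{j})$. The classes $\theta_{j}$ are graph-null, so the unitary categories $\mV_{j}$ have isomorphic modular data. By (\ref{eq:DW}),
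$$
|\tau_{\mV_{j}}(M)|=|\tau_{E,\theta}(M)|^{j}\;\tau_{E,0}(M)^{k-j},
$$
and this is strictly decreasing in $j$.

Assume next that $L \neq \emptyset$ and that its exterior $X$ is not a graph manifold. Some prime summand $X_{0}$ of $X$ has a hyperbolic piece. If $X_{0}$ is closed, it is a summand of the double $DX$. Otherwise $X_{0}$ is irreducible with incompressible toral boundary, and its double is a summand of $DX$ having a hyperbolic piece. In both cases $DX$ is not a graph manifold. Apply the first part of the proof to $DX$. By (\ref{eq:double}), the pairwise distinct numbers $|\tau_{\mV_{j}}(DX)|$ are the sums $\sum_{\lambda}|\tau_{\mV_{j}}(M,L_{\lambda})|^{2}$.
\end{proof}

\end{document}
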